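\documentclass{amsart}

\numberwithin{equation}{section}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage[colorlinks]{hyperref}

\newtheorem{thmm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conv}[thm]{Convention}
\newtheorem{rem}[thm]{Remark}

\newcommand\cD{{\mathcal D}}
\newcommand\cG{{\mathcal G}}
\newcommand\cH{{\mathcal H}}
\newcommand\cL{{\mathcal L}}
\newcommand\cN{{\mathcal N}}
\newcommand\cO{{\mathcal O}}
\newcommand\cP{{\mathcal P}}
\newcommand\bE{{\mathbb E}}
\newcommand\bN{{\mathbb N}}
\newcommand\bP{{\mathbb P}}
\newcommand\bQ{{\mathbb Q}}
\newcommand\bR{{\mathbb R}}
\newcommand\bT{{\mathbb T}}
\newcommand\bZ{{\mathbb Z}}
\newcommand\ve{\varepsilon}
\newcommand\vf{\varphi}
\newcommand{\Leb}{{\mathfrak m}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\vol}{\operatorname{vol}}

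\begin{document}

\title[Quenched CLT under aperiodic driving]{Quenched CLT and exponential mixing for conservative maps under arbitrary aperiodic driving}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove exponential mixing and a quenched Central Limit Theorem (CLT) for sequences of conservative diffeomorphisms of an arbitrary closed manifold. No hyperbolicity is assumed of the maps, and no independence, mixing or entropy is assumed of the process that selects them. For every aperiodic ergodic process, the families of maps with these properties are dense among the continuous ones. For a Diophantine translation of a torus they can be taken $C^\infty$, and they are $C^r$ dense for $r$ below a fixed multiple of the number of frequencies. In particular, every closed connected manifold of dimension at least two carries a smooth incompressible flow, quasi-periodic in time, that mixes exponentially. The main tool is a norm of the two-point transfer operator which becomes submultiplicative when a very small random map is inserted between two blocks of the sequence.
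\end{abstract}
\maketitle

\section{introduction}
A deterministic system in a varying environment is described by a composition of different maps. The example that motivated Ayyer, Liverani and Stenlund \cite{ALS} is a Lorentz gas with randomly displaced obstacles. There the successive maps are conservative, but they are far from independent, because the disorder is frozen and is met again at each return; see \cite{AL,DL}. In \cite{ALS} this difficulty was set aside, and a quenched CLT was proved for i.i.d.\ compositions of toral automorphisms with a common cone field.

That theorem rests on the hyperbolicity of the maps and on the independence of the choices. Later work has mostly relaxed one of these hypotheses by relying on the other. If the maps are uniformly hyperbolic, the sequence can be very general \cite{Ba,CLR,DFGV}. If the sequence is independent or Markovian, hyperbolicity can be replaced by nondegenerate noise \cite{DKK,BBP,BCG} or by expansion on average. Under hypotheses of the latter type there are now theorems on exponential mixing \cite{DD1,DD2}, ergodicity \cite{DDZ}, equidistribution \cite{BZ} and quenched limit laws \cite{BH}. These results leave open what happens when the maps are not hyperbolic and the sequence has no randomness, for instance when it is quasi-periodic. Deterministic examples are already scarce: the time-periodic exponential mixer of \cite{ELM} is uniformly hyperbolic, and its velocity field is only Lipschitz.

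Here we drop both hypotheses. The sequence of maps is read along the orbits of a given ergodic system, which we only require to be aperiodic. We show that an arbitrarily small change of the maps makes almost every sequence exponentially mixing and makes it satisfy the CLT. The change is random, but it is frozen once and for all, and the driving orbit returns infinitely often to each piece of it. Aperiodicity cannot be dropped, because of KAM tori. As far as we know, even the existence of a smooth quasi-periodic exponential mixer on $\bT^2$ is new.

Frozen disorder acts like independent noise until the first return. This gives mixing up to some finite time, at a small rate. The difficulty is to keep that rate for all later times, when only much weaker perturbations are still unvisited. We attach to each diffeomorphism $T$ a number $\Phi(T)$ that controls both its correlations and its derivative. If $\xi$ is a random diffeomorphism of size $s$, then, on average and up to logarithmic factors,
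\[
\Phi(T''\circ\xi\circ T')\lesssim s^{-q}\,\Phi(T'')\,\Phi(T').
\]
Thus joining two blocks of the sequence costs only $\log(1/s)$ in the exponent, and these losses are summable over all time scales.

The use of two copies of the system comes from \cite{ALS,DKK}. The computation behind the above inequality is a local form of the orthogonality relations of Duflo and Moore \cite{DM}. The induction on scales is in the spirit of the work of Young \cite{Yo} and of Goldstein and Schlag \cite{GS} on Lyapunov exponents of quasi-periodic matrix products.

Section \ref{sec:results} describes the model and states the theorems. Section \ref{sec:gap} introduces $\Phi$ and studies the averaged two-point transfer operator. In Section \ref{sec:average} we define the perturbation and derive estimates averaged over it. Section \ref{sec:mixing} turns these into quenched exponential mixing, and Section \ref{sec:quenched} proves the CLT.

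\begin{conv}
The letters $C$ and $c$ stand for positive constants whose value may change from line to line. They may depend on the manifold, on the unperturbed maps and on the fixed exponents, but not on the realization of the perturbation or on its starting level $k_0$. Further dependence is shown by subscripts.
\end{conv}

\section{The model and the results}\label{sec:results}
Let $M$ be a closed connected Riemannian manifold of dimension $d\geq 2$, with volume $\Leb$ normalized to one. Let $\cD$ be the group of $C^\infty$ diffeomorphisms preserving $\Leb$, and let $G=SL(d,\bR)$. The proofs apply without change when $M$ is symplectic, $\Leb$ is the Liouville measure, $\cD$ is the group of symplectomorphisms and $G=Sp(d,\bR)$. A vector field is \emph{conservative} if it is divergence free in the first case and Hamiltonian in the second. All charts are volume preserving (Moser) or symplectic (Darboux).

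The \emph{driving} consists of a compact metric space $\Omega$, an invertible measurable map $\tau:\Omega\to\Omega$ and an ergodic invariant Borel probability $\bP$. It is \emph{aperiodic} if $\bP$ has no atoms. A \emph{family} is a continuous map $\omega\mapsto T_\omega$ from $\Omega$ to $\cD$. For a real observable $f$ with $\Leb(f)=0$ we set
\[
T^n_\omega:=T_{\tau^{n-1}\omega}\circ\dots\circ T_{\tau\omega}\circ T_\omega,
\qquad S_N(\omega):=\sum_{j=0}^{N-1}f\circ T^j_\omega .
\]
The model of \cite{ALS} is the case in which $\tau$ is a Bernoulli shift and $T_\omega$ is a toral automorphism depending on one symbol. We write $H^\beta$ for the Sobolev space on $M$. Every H\"older function belongs to $H^\beta$ for some $\beta>0$.

\begin{thmm}\label{thm:general}
Let the driving be aperiodic and let $\bar T$ be any family. For each $m\in\bN$ and $\ve>0$ there is a family $T$, with $\sup_\omega \dist_{C^m}(T_\omega,\bar T_\omega)<\ve$, and there is $\gamma>0$, such that the following holds for $\bP$-almost every $\omega$.
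\begin{enumerate}[(a)]
\item For all $\beta>0$, all $u,v\in H^\beta$ and all $n\geq0$,
\[
\bigl|\Leb(u\circ T^n_\omega\cdot v)-\Leb(u)\Leb(v)\bigr|\leq C_{\omega,\beta}\,e^{-\frac{\beta}{d+2\beta}\gamma n}\,\|u\|_{H^\beta}\|v\|_{H^\beta}.
\]
\item For $\Leb$-almost every $x$, $\ \liminf_n \frac1n\log\|D_xT^n_\omega\|\geq\gamma/d$.
\item For all $\beta>0$ and all real $f\in H^\beta$ with $\Leb(f)=0$,
\[
N^{-\frac12}S_N(\omega)\Rightarrow\cN(0,\Sigma^2)\quad\text{under }\Leb,
\]
where
\begin{equation}\label{eq:variance}
\Sigma^2=\Leb(f^2)+2\sum_{n=1}^\infty\int\Leb(f\cdot f\circ T^n_{\omega'})\,\bP(d\omega').
\end{equation}
\end{enumerate}
Moreover, $\Sigma^2=0$ if and only if $f(x)=\psi(\omega,x)-\psi(\tau\omega,T_\omega x)$ for some $\psi\in L^2(\bP\times\Leb)$.
\end{thmm}

For quasi-periodic driving the family can be taken smooth in $\omega$ as well. Let $\Omega=\bT^D$, let $\tau\omega=\omega+\alpha$, let $\bP$ be Lebesgue measure, and suppose that
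\begin{equation}\label{eq:dioph}
\dist(j\alpha,0)\geq c\,|j|^{-1/\kappa}\qquad\text{for all } j\in\bZ\setminus\{0\}.
\end{equation}
For almost every $\alpha$ this holds with every $\kappa<D$.

\begin{thmm}\label{thm:torus}
Assume \eqref{eq:dioph}, let $0\leq r<\kappa/4$, and let $(\omega,x)\mapsto\bar T_\omega(x)$ be $C^\infty$. Then the family $T$ in Theorem \ref{thm:general} can be chosen $C^\infty$ in $(\omega,x)$ and $\ve$-close to $\bar T$ in the norm of $C^r(\bT^D,C^m)$. In addition, the constant $C_{\omega,\beta}$ in (a) is integrable in $\omega$.
\end{thmm}

Thus, for typical frequencies, the approximation holds in $C^r$ as soon as there are more than $4r$ of them. A single frequency already gives the following.

\begin{cor}\label{cor:flow}
Let $\alpha\in\bR$ be Diophantine. There are $\gamma>0$ and a conservative vector field $V(\theta,\cdot)$ on $M$, of class $C^\infty$ in $(\theta,x)\in\bT^2\times M$, with the following property. For almost every $\theta$, each zero mean solution of
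\[
\partial_t\varrho+V\bigl(\theta+t(1,\alpha),\cdot\,\bigr)\cdot\nabla\varrho=0
\]
satisfies $\|\varrho(t)\|_{H^{-1}}\leq C_\theta e^{-\gamma t}\|\varrho(0)\|_{H^1}$ for all $t\geq0$.
\end{cor}

\begin{rem}
If the driving is periodic, then one is iterating a single diffeomorphism, and KAM theory gives $C^\infty$ open sets of non-ergodic maps \cite{Yc}. So aperiodicity is exactly the condition under which Theorem \ref{thm:general} holds. Likewise, some bound on $r$ is needed in Theorem \ref{thm:torus}, since invariant tori of twist maps survive a sufficiently smooth small quasi-periodic forcing \cite{BHS}. We do not claim that $\kappa/4$ is optimal. In fact, the proof of Theorem \ref{thm:general} allows any $r<\kappa/2$ if $T$ is only required to be $C^r$ in $\omega$.
\end{rem}

\begin{rem}
The family $T$ is obtained from $\bar T$ by an explicit random perturbation, which succeeds almost surely in Theorem \ref{thm:general}, and with probability close to one in Theorem \ref{thm:torus}. We do not prove that the conclusions persist under further perturbation, or that they hold for every $\omega$. Also, the driving does not depend on the point $x$, so the theorems do not cover the Lorentz gas itself.
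\end{rem}

\section{Spectral properties of the transfer operators}\label{sec:gap}
Let $\cH$ be the space of complex $L^2$ functions of zero mean, and for $T\in\cD$ let $U_Tu:=u\circ T$. The \emph{two-point transfer operator} acts on Hilbert--Schmidt operators on $\cH$ by
\[
\cL_TX:=U_TXU_T^*.
\]
In terms of kernels it is the composition with $T\times T$. It is unitary for the product $\langle X,Y\rangle=\tr(XY^*)$, it preserves positivity, and $\cL_{T\circ T'}=\cL_{T'}\cL_T$.

Throughout, $\lambda,\mu,\eta$ range over $\{1,2,4,\dots\}$. Put
\[
K_\lambda:=(1-\lambda^{-2}\Delta)^{-d},\qquad |u|_\lambda^2:=\langle K_\lambda u,u\rangle,\qquad E_\lambda:=\lambda^{-d/2}K_\lambda|_{\cH}.
\]
The norm $|\cdot|_\lambda$ is uniformly equivalent to the dual of $\|w\|_{L^2}+\lambda^{-d}\|w\|_{H^d}$. Hence multiplication by a smooth function and composition with a diffeomorphism are bounded for $|\cdot|_\lambda$, uniformly in $\lambda$. The bounds depend only on the $C^d$ norms of the function, the map and its inverse.

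Since $K_\lambda=\frac1{(d-1)!}\int_0^\infty t^{d-1}e^{-t}e^{t\Delta/\lambda^2}dt$, the Gaussian bounds for the heat kernel show that the kernel $k_\lambda$ of $K_\lambda$ satisfies
\begin{equation}\label{eq:kernel}
c\,\lambda^d\,\mathbf 1_{\{\lambda\dist(x,x')\leq1\}}\leq k_\lambda(x,x')\leq C\lambda^de^{-c\lambda\dist(x,x')}.
\end{equation}
Our basic quantities are
\[
\phi_{\lambda\mu}(T):=\langle\cL_TE_\lambda,E_\mu\rangle\geq0,\qquad \Phi(T):=\sup_{\lambda,\mu}\phi_{\lambda\mu}(T).
\]

\begin{lem}\label{lem:basic}
For every $T\in\cD$ the following holds.
\begin{enumerate}[(i)]
\item $\phi_{\lambda\mu}(T)\leq C\min(\lambda/\mu,\mu/\lambda)^{d/2}$. In particular $\Phi(T)\leq C$, $\|E_\lambda\|\leq C$ in the Hilbert--Schmidt norm, and for all $n\geq1$
\begin{equation}\label{eq:rows}
\sup_\lambda\sum_\mu\phi_{\lambda\mu}(T)\leq Cn\bigl(\Phi(T)+e^{-n}\bigr).
\end{equation}
\item $C^{-1}\Phi(T)\leq\Phi(h\circ T\circ h')\leq C\Phi(T)$ for $h,h'\in\cD$, where $C$ depends only on the $C^d$ norms of $h^{\pm1}$ and $h'^{\pm1}$.
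\item $|\langle U_Tu,v\rangle|\leq C_\beta\,\Phi(T)^{\frac\beta{d+2\beta}}\|u\|_{H^\beta}\|v\|_{H^\beta}$ for $u,v\in\cH\cap H^\beta$.
\end{enumerate}
\end{lem}
\begin{proof}
We have $0\leq K_\lambda\leq1$ and $\tr K_\lambda\leq C\lambda^d$, which gives the first bound in (i). For \eqref{eq:rows}, bound by $\Phi(T)$ the $\cO(n)$ terms with $|\log(\lambda/\mu)|\leq n$. The others add up to at most $Ce^{-nd/2}$.

Item (ii) follows from the operator inequalities $U_h^{\pm1}K_\lambda U_h^{\mp1}\leq CK_\lambda$.

For (iii), let $\Pi$ be the spectral projection of $-\Delta|_\cH$ on $[0,\lambda^2]$. As $\Pi\leq2^dK_\lambda$, we have $\|\Pi U_T\Pi\|^2\leq\tr(U_T\Pi U_T^*\Pi)\leq C\lambda^d\Phi(T)$. Therefore
\[
|\langle U_Tu,v\rangle|\leq C_\beta\bigl(\lambda^{d/2}\Phi(T)^{1/2}+\lambda^{-\beta}\bigr)\|u\|_{H^\beta}\|v\|_{H^\beta},
\]
and we optimize in $\lambda$.
\end{proof}

We will have to average $\Phi$, which is a supremum over infinitely many scales. The next lemma shows that few scales matter. This is the reason for the normalization $\lambda^{-d/2}$.

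\begin{lem}\label{lem:scales}
Let $A,n\geq1$ and suppose that $\|T^{\pm1}\|_{C^2}\leq e^{An}$. Then
\begin{align}
\Phi(T)&\leq C_A\sum_{\lambda,\mu\leq e^{C_An}}\phi_{\lambda\mu}(T)+C_Ae^{-n},\label{eq:finite}\\
\int\|D_xT\|^{-d}\,\Leb(dx)&\leq C_A\bigl(\Phi(T)+e^{-n}\bigr).\label{eq:lyap}
\end{align}
\end{lem}
\begin{proof}
By Lemma \ref{lem:basic}(i) we may assume that $|\log(\lambda/\mu)|\leq n$. Choose $\rho=e^{-C_An}\leq e^{-n}$ so that, for $v\in T_xM$ with $|v|\leq\rho$, the distance between $Tx$ and $T(\exp_xv)$ is within a factor two of $|D_xT\,v|$. Suppose that $\lambda,\mu\geq\rho^{-2}$. Restoring the constant functions, we have
\[
\phi_{\lambda\mu}(T)+(\lambda\mu)^{-d/2}=(\lambda\mu)^{-d/2}\iint k_\lambda(Tx,Tx')\,k_\mu(x,x')\,\Leb(dx)\Leb(dx').
\]
By \eqref{eq:kernel}, the pairs at distance larger than $\rho$ contribute at most $Ce^{nd/2}\mu^de^{-c\sqrt\mu}\leq Ce^{-n}$. For the other pairs write $x'=\exp_xv$ and use both sides of \eqref{eq:kernel}. For any norm $p$ on $\bR^d$, the integral $\int e^{-cp(v)}dv$ is a fixed multiple of $\vol\{p\leq1\}$. Hence $cW-Ce^{-n}\leq\phi_{\lambda\mu}(T)\leq CW+Ce^{-n}$, where
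\[
W:=(\lambda\mu)^{d/2}\int\vol\bigl\{v\in T_xM:\ \lambda|D_xT\,v|\leq1,\ \mu|v|\leq1\bigr\}\,\Leb(dx).
\]
Rescaling $v$ shows that $W$ depends only on $\lambda/\mu$. So each such pair $(\lambda,\mu)$ can be replaced by one with the same ratio and with $\lambda,\mu\leq2e^n\rho^{-2}$. The pairs with $\min(\lambda,\mu)<\rho^{-2}$ already lie in this range, and \eqref{eq:finite} follows. For $\lambda=\mu$ we have $W\geq c\int\|D_xT\|^{-d}d\Leb$, because $\|D_xT\|\geq1$. This gives \eqref{eq:lyap}.
\end{proof}

We now construct the random diffeomorphism. In a chart, call \emph{affine} the fields $x\mapsto Bx+w$ with $B$ in the Lie algebra of $G$. They form a Lie algebra of dimension $q:=d+\dim G$. Each of them agrees, on a given ball, with a conservative field supported in a slightly larger ball. To see this, cut off its Hamiltonian, or a $(d-2)$-form that is a primitive of its flux.

The flow of a field $X_i$ is denoted by $\vf_i^t$. For $F\in L^2(M\times M)$ we write
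\[
\delta_i(F,t):=\|F\circ(\vf_i^t\times\vf_i^t)-F\|_{L^2}.
\]
This is an even and subadditive function of $t$.

\begin{lem}\label{lem:fields}
There are finitely many conservative fields $X_i$ such that
\[
\sum_i\int_{-1}^1\delta_i(F,t)^2\,dt\geq c\,\|F\|_{L^2}^2
\]
for every $F\in L^2(M\times M)$ of zero mean.
\end{lem}
\begin{proof}
Take a countable base of coordinate balls. For each ball take cut-offs, supported in the doubled ball, of a basis of the affine fields that includes the coordinate translations. If no finite subfamily works, there are unit vectors $F_n$ of zero mean with $\int_{-1}^1\delta_i(F_n,t)^2dt\to0$ for every $i$. By subadditivity, $\delta_i(F_n,t)\to0$ uniformly for $|t|\leq1$.

Near a pair $x\neq x'$ our flows translate the two points independently. So, in $L^2$ of a neighborhood of $(x,x')$, the distance from $F_n$ to the constants tends to zero. The complement of the diagonal is connected, as $d\geq2$. Hence there are constants $c_n$ such that $F_n-c_n\to0$ locally in $L^2$ off the diagonal.

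Since $\|F_n-c_n\|_{L^2}\geq1$, the probability measures with density proportional to $|F_n-c_n|^2$ concentrate on the diagonal. They are asymptotically invariant under each flow. Push them forward by the map that sends a nearby pair $(x,x')$ to the line through $\exp_x^{-1}x'$, and pass to a limit. We obtain a probability measure on the projectivized tangent bundle that is invariant under all the flows.

Over each ball, invariance under small translations forces this measure to be the product of Lebesgue measure and a finite measure on projective space. The second factor is invariant under a neighborhood of the identity in $G$, hence under $G$. It therefore vanishes, since $G$ preserves no probability measure on projective space \cite{Fu}. This is a contradiction.
\end{proof}

Fix finitely many triples of concentric coordinate balls $B_j\Subset B_j'\Subset B_j''$ such that the $B_j$ cover $M$. To the fields of Lemma \ref{lem:fields} append, for each $j$, a string of $q$ consecutive conservative fields that agree on $B_j''$ with a basis of the affine fields. Call the resulting list $X_1,\dots,X_p$. For $t\in[-1,1]^p$ and $s\geq0$ set
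\[
\xi_{s,t}:=\vf_1^{st_1}\circ\dots\circ\vf_p^{st_p},\qquad \cP_s:=\bE\,\cL_{\xi_{s,t}},
\]
where $t$ is uniformly distributed.

\begin{lem}\label{lem:noise}
There is $s_*>0$ such that the following holds for $0<s\leq s_*$.
\begin{enumerate}[(i)]
\item $\|\cP_s\|\leq e^{-cs^2}$ on the Hilbert--Schmidt operators on $\cH$.
\item For each positive Hilbert--Schmidt operator $X$, in the sense of quadratic forms,
\[
\cP_sX\leq Cs^{-q}\sum_\eta\langle X,E_\eta\rangle\,E_\eta .
\]
\end{enumerate}
\end{lem}
\begin{proof}
(i) The kernels in question are functions of zero mean on $M\times M$, and $\cP_s=P_p\cdots P_1$, where $P_i$ is the average over $t_i$ of the composition with $\vf_i^{st_i}\times\vf_i^{st_i}$. For independent copies $t_i,t_i'$,
\[
\|F\|^2-\|P_iF\|^2=\tfrac12\,\bE\,\delta_i\bigl(F,s(t_i-t_i')\bigr)^2\geq c\,\bE\,\delta_i(F,st_i)^2\geq c\,\|P_iF-F\|^2 .
\]
Let $\|F\|=1$ and $\epsilon:=1-\|\cP_sF\|^2$. Applying this inequality to $F$, $P_1F$, $P_2P_1F,\dots$ shows that all these vectors are within $C\sqrt\epsilon$ of $F$. It also shows that $\bE\,\delta_i(F,st_i)^2\leq C\epsilon$ for each $i$. With $l=\lceil1/s\rceil$, subadditivity gives
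\[
\int_{-1}^1\delta_i(F,t)^2dt\leq l^2\int_{-1}^1\delta_i(F,t/l)^2dt\leq l^3s\int_{-1}^1\delta_i(F,st)^2dt\leq Cs^{-2}\epsilon .
\]
By Lemma \ref{lem:fields}, $\epsilon\geq cs^2$.

(ii) By the spectral theorem we may assume that $X$ has rank one. So we must prove that
\begin{equation}\label{eq:wavelet}
\bE\,|\langle u\circ\xi_{s,t},v\rangle|^2\leq Cs^{-q}\sum_\eta\eta^{-d}\,|u|_\eta^2\,|v|_\eta^2 .
\end{equation}
Using a partition of unity, it is enough to estimate the left side with $u$ replaced by $\chi u$, where $\chi$ is smooth and supported in some $B_j$. Write $\xi_{s,t}=h_+\circ h\circ h_-$, where $h$ is the composition of the $q$ flows attached to $B_j$, and condition on $h_\pm$. Let $\tilde\chi$ be a cut-off equal to one on $B_j'$ and supported in $B_j''$. Put $u':=(\chi u)\circ h_+$ and $v':=\tilde\chi\cdot v\circ h_-^{-1}$. If $s_*$ is small, then in the chart
\[
\langle(\chi u)\circ\xi_{s,t},v\rangle=\int_{\bR^d}u'(Ax+w)\,\overline{v'(x)}\,dx ,
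\]
where $x\mapsto Ax+w$ is the affine map that agrees with $h$ on $B_j'$.

The $q$ flow times are local coordinates on the group $G\ltimes\bR^d$. Hence the law of $(A,w)$ is at most $Cs^{-q}\,dA\,dw$, where $dA$ is Haar measure restricted to a fixed compact subset of $G$. Integrating over all $w\in\bR^d$ and using Plancherel's theorem, we bound the conditional expectation by
\[
Cs^{-q}\int_{\bR^d}|\hat u'(\zeta)|^2\int|\hat v'(A^T\zeta)|^2\,dA\,d\zeta .
\]
The group $G$ acts transitively on $\bR^d\setminus\{0\}$, so $A\mapsto A^T\zeta$ is a submersion. By scaling, the image of $dA$ has density at most $C|\zeta|^{-d}$ and is supported in the ball of radius $C|\zeta|$.

Duality gives $\int_{|\zeta|\leq C\eta}|\hat u'|^2\leq C|u|_\eta^2$, and likewise for $v'$. Hence the shell $\eta/2<|\zeta|\leq\eta$ contributes at most $C\eta^{-d}|u|_\eta^2|v|_\eta^2$ to the double integral. For $|\zeta|\leq1$ we use $|\hat v'(A^T\zeta)|\leq C|v|_1$, which holds because the left side is the pairing of $v$ with a function of bounded $H^d$ norm. Summing the contributions gives \eqref{eq:wavelet}.
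\end{proof}

We record two consequences. Let $\xi_1,\xi_2,\dots$ be independent copies of $\xi_{s,t}$, and let $V,V_1,\dots,V_K\in\cD$ be fixed. All the operators involved preserve positivity, so we can iterate Lemma \ref{lem:noise}(ii). This gives
\begin{equation}\label{eq:chain}
\begin{split}
&\bE\,\phi_{\lambda\mu}(V_K\circ\xi_{K-1}\circ V_{K-1}\circ\dots\circ\xi_1\circ V_1)\\
&\qquad\leq(Cs^{-q})^{K-1}\sum_{\eta_1,\dots,\eta_{K-1}}\phi_{\lambda\eta_{K-1}}(V_K)\cdots\phi_{\eta_2\eta_1}(V_2)\,\phi_{\eta_1\mu}(V_1).
\end{split}
\end{equation}
Also, since $\sum_\eta\langle E_\eta u,u\rangle\leq C\|u\|_{L^2}^2$, two applications of the same lemma give
\begin{equation}\label{eq:sandwich}
\bE\,|\langle u\circ\xi_2\circ V\circ\xi_1,v\rangle|^2\leq Cs^{-2q}\,\Phi(V)\,\|u\|_{L^2}^2\|v\|_{L^2}^2,\qquad u,v\in\cH .
\end{equation}
Note that \eqref{eq:sandwich} requires no regularity of $u$ and $v$.

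\section{Averaged estimates}\label{sec:average}
The perturbation is built from \emph{levels} $k\geq k_0$. Level $k$ consists of an amplitude $s_k\in[2^{-k^2},s_*]$ and a finite collection of \emph{cells}. A cell $\iota$ is specified by a continuous function $\chi_\iota:\Omega\to[0,1]$. We require that $\sum_ks_k\leq1$, and that the cells of each level split into at most $C$ \emph{layers}, the functions in one layer having disjoint supports.

We call $\omega$ \emph{$k$-fresh} if some cell $\iota$ of level $k$ satisfies
\[
\chi_\iota(\omega)=1,\qquad\chi_\iota(\tau^j\omega)=0\quad\text{for }1\leq|j|\leq2^k .
\]
The first such cell is the \emph{private cell} of $\omega$ at level $k$. The cells will always be chosen so that
\begin{equation}\label{eq:fresh}
\bP(\omega\text{ is not $k$-fresh})\leq2^{-10k}.
\end{equation}

Attach to the cells independent variables $t_\iota$, uniform in $[-1,1]^p$. Their joint law is denoted by $\bQ$, and $\bE$ now stands for the expectation under $\bQ$. List the cells as $\iota_1,\iota_2,\dots$, by level and then by layer. For a cell $\iota$ of level $k$ put $\xi_\iota(\omega):=\xi_{s_k\chi_\iota(\omega),t_\iota}$, and define
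\begin{equation}\label{eq:perturbation}
T_\omega:=\cdots\circ\xi_{\iota_2}(\omega)\circ\xi_{\iota_1}(\omega)\circ\bar T_\omega .
\end{equation}

The infinite composition of the maps $\xi_\iota(\omega)$ is the time one map of a conservative field $Z(\sigma,\omega,\cdot)$, $\sigma\in[0,1]$. Indeed, give level $k$ a time interval of length $2^{k_0-k-1}$, and divide it equally among the layers and the $p$ flows. On each piece let $Z$ be $s_k\sum_\iota\chi_\iota(\omega)t_{\iota,i}X_i$, the sum running over the layer, times a bump function of $\sigma$ with integral one. Then $\int\|Z\|_{C^m}d\sigma\leq C_m\sum_ks_k$.

It follows that $T$ is a family and that $\dist_{C^m}(T_\omega,\bar T_\omega)\leq C_m\sum_ks_k$. All partial compositions in \eqref{eq:perturbation}, and their inverses, are uniformly bounded in each $C^m$. In particular, Lemma \ref{lem:scales} applies to $T^n_\omega$ with a fixed $A$.

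Set
\[
\Psi_n(\omega):=\Phi(T^n_\omega)+e^{-n},\qquad g_n(\omega):=-\log\Psi_n(\omega).
\]
By Lemma \ref{lem:basic}, $-C\leq g_n\leq n$ and
\begin{equation}\label{eq:step}
|g_{n+1}(\omega)-g_n(\omega)|+|g_{n+1}(\omega)-g_n(\tau\omega)|\leq C .
\end{equation}
For a splitting $n=n_1+\dots+n_K$, with partial sums $m_0=0,m_1,\dots,m_K=n$, define the \emph{defect}
\[
R(\omega):=\sum_{j=1}^Kg_{n_j}(\tau^{m_{j-1}}\omega)-g_n(\omega).
\]
It always satisfies $R\leq n+C$.

\begin{lem}\label{lem:averaged}
Let $k\geq k_0$, $n\leq2^k$ and $\omega\in\Omega$. In each item, $\bE'$ is the expectation over the variables of the private cells of the listed points, all the other variables being fixed.
\begin{enumerate}[(i)]
\item If $\omega,\tau\omega,\dots,\tau^{n-1}\omega$ are $k$-fresh, then $\bE'\,\Psi_n(\omega)\leq Cn^2e^{-cs_k^2n}$.
\item If $\tau^{m_1}\omega,\dots,\tau^{m_{K-1}}\omega$ are $k$-fresh, then $\bE'\,e^{R(\omega)}\leq e^{CKk^2}$.
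\end{enumerate}
\end{lem}
\begin{proof}
The private cells in question are distinct. Each of their variables enters $T^n_\omega$ exactly once, through a copy of $\xi_{s_k,t}$.

In case (i), $\bE'\cL_{T^n_\omega}$ is thus a product of $n$ factors $\cP_{s_k}$ separated by unitary operators. Lemma \ref{lem:noise}(i) gives $\bE'\phi_{\lambda\mu}(T_\omega^n)\leq Ce^{-cs_k^2n}$. Now sum over the $\cO(n^2)$ pairs in \eqref{eq:finite}.

In case (ii), $T^n_\omega=V_K\circ\xi_{K-1}\circ\dots\circ\xi_1\circ V_1$, where the $V_j$ do not depend on the private variables. Each $V_j$ is obtained from the $j$th block $T^{n_j}_{\tau^{m_{j-1}}\omega}$ by composing on the two sides with uniformly bounded maps. By Lemma \ref{lem:basic}(ii), $\psi_j:=\Phi(V_j)+e^{-n_j}$ is within a factor $C$ of $\Psi_{n_j}(\tau^{m_{j-1}}\omega)$, for all values of the private variables. From \eqref{eq:chain} and \eqref{eq:rows},
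\[
\bE'\phi_{\lambda\mu}(T^n_\omega)\leq\prod_{j=1}^K\bigl(Cs_k^{-q}n_j\psi_j\bigr).
\]
Use \eqref{eq:finite} and $e^{-n}\leq\prod_j\psi_j$ to get $\bE'e^{R}\leq Cn^2(Cs_k^{-q}n)^K$. Finally, $n\leq2^k$ and $s_k\geq2^{-k^2}$.
\end{proof}

\section{Quenched mixing}\label{sec:mixing}
Fix $a\in(0,\frac12)$ and put $b:=1-2a$. In the setting of each of the two theorems we will choose the levels so that, on a set of perturbations of positive $\bQ$-measure,
\begin{gather}
\liminf_{n\to\infty}\frac{g_n(\omega)}n>\gamma\quad\text{for some $\gamma>0$ and $\bP$-almost every $\omega$},\label{eq:goal1}\\
\sup_n\ n^7\,\bP\bigl(g_n<n^{b/2}\bigr)<\infty .\label{eq:goal2}
\end{gather}
Statement (a) follows from \eqref{eq:goal1} and Lemma \ref{lem:basic}(iii). Statement (b) follows from \eqref{eq:goal1}, \eqref{eq:lyap} and the Borel--Cantelli lemma. The bound \eqref{eq:goal2} will be used for the CLT.

\subsection{Arbitrary aperiodic driving}
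Since $\bP$ is ergodic and has no atoms, almost no point is periodic. So for each $k$ there is $\rho>0$ such that the set of points that return within distance $\rho$ of themselves, at some time $1\leq|j|\leq2^k$, has measure less than $2^{-10k-1}$. Choose finitely many disjoint compact sets of diameter less than $\rho/2$, of total measure at least $1-2^{-10k-1}$. Let the $\chi_\iota$ equal one on these sets and have disjoint supports of diameter less than $\rho$. Then \eqref{eq:fresh} holds. Take $s_k=2^{-ak}$, with $k_0$ so large that $T$ is as close to $\bar T$ as required.

In this subsection, norms and probabilities refer to $\bQ\times\bP$. Apply Lemma \ref{lem:averaged}(i) with $2^{k-1}<n\leq2^k$, together with \eqref{eq:fresh} and Markov's inequality. For $n\geq2^{k_0}$ we get
\begin{equation}\label{eq:initial}
(\bQ\times\bP)\bigl(g_n<n^{b/2}\bigr)\leq Cn^{-9}.
\end{equation}
Multiplying by $n^7$ and summing over $n$ proves \eqref{eq:goal2} for almost every perturbation.

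Next consider the defect $R$ of a splitting of $n\geq2^{k_0}$ into two parts. If the splitting point is $k$-fresh, then $R-Ck^2$ has an exponential upper tail, by Lemma \ref{lem:averaged}(ii). The opposite event has probability at most $2^{-10k}$, and on it $R\leq C2^k$. Hence
\begin{equation}\label{eq:defect}
\|R^+\|_{L^4}\leq C\log^2n .
\end{equation}

Fix $l\geq k_0$. Put $R_l:=(2^{bl/2}-g_{2^l})^+$, so that $\|R_l\|_{L^2}\leq C$ by \eqref{eq:initial}. For $j>l$, let $R_j$ be the positive part of the defect of the splitting $2^j=2^{j-1}+2^{j-1}$.

Let $n$ be a multiple of $2^l$. Following the binary expansion of $n$, split $[0,n)$ successively into dyadic intervals of decreasing length. This takes at most $\log_2n$ splittings. By \eqref{eq:defect}, the probability that one of their defects exceeds $n^{3/4}$ is at most $Cn^{-3}\log^9n$. So almost surely this happens for only finitely many $n$. Now bisect each dyadic interval repeatedly, down to length $2^l$. For all large $n$ we obtain
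\[
g_n(\omega)\geq\frac n{2^l}\,2^{bl/2}-\sum_{j\geq l}\ \sum_{0\leq i<\lfloor n/2^j\rfloor}R_j(\tau^{i2^j}\omega)-n^{3/4}\log_2n .
\]
Let $R_j^*:=\sup_m\frac1m\sum_{i<m}R_j\circ\tau^{i2^j}$. The maximal ergodic inequality for $\tau^{2^j}$ gives $\|R_j^*\|_{L^2}\leq2\|R_j\|_{L^2}\leq Cj^2$. In view of \eqref{eq:step}, almost surely
\[
\liminf_{n\to\infty}\frac{g_n}n\geq2^{-l}\Bigl(2^{bl/2}-\sum_{j\geq l}2^{l-j}R_j^*\Bigr),
\]
and the last sum has $L^2$ norm at most $Cl^2$. So the lower limit is positive with probability at least $1-Cl^42^{-bl}$. Letting $l\to\infty$, it is positive almost surely. By \eqref{eq:step} it is $\tau$-invariant, hence $\bP$-almost surely constant for each perturbation. This proves \eqref{eq:goal1} for $\bQ$-almost every perturbation.

\subsection{Diophantine translations}
Let $\rho_k$ be a small constant multiple of $2^{-k/\kappa}$. At level $k$ take a cubic grid on $\bT^D$ with mesh comparable to $\rho_k$ and an even number of cubes per side. Let $\chi_\iota$ be a smooth bump, equal to one on a cube and supported in the concentric cube enlarged by a factor $3/2$, with $\|\chi_\iota\|_{C^j}\leq C_j\rho_k^{-j}$. There are $2^D$ layers. By \eqref{eq:dioph}, every point is $k$-fresh.

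Choose $a$ with $2r/\kappa<a<\frac12$. Let $N_0$ be a large power of two, and set
\[
N_{i+1}:=N_i^2,\qquad 2^{k_0}:=N_1,\qquad s_{k_0}:=N_0^{-a},\qquad s_k:=2^{-k^2}\quad(k>k_0).
\]
The field $Z$ is then $C^\infty$ in $(\sigma,\omega,x)$ and flat at $\sigma=0$ and $\sigma=1$. So $T$ is $C^\infty$. Moreover,
\[
\int_0^1\|Z\|_{C^r(\bT^D,C^m)}\,d\sigma\leq C_m\sum_ks_k\rho_k^{-r}\leq C_mN_0^{2r/\kappa-a},
\]
so $T\to\bar T$ in $C^r(\bT^D,C^m)$ as $N_0\to\infty$.

Only the first level is now strong enough to produce mixing by itself, so we no longer have \eqref{eq:initial}. Instead we show that poorly mixing blocks are sparse along \emph{every} orbit of $\tau$. With a small constant $c_0$, put
\[
\epsilon_i:=N_i^{-b/4},\qquad\Gamma_0:=c_0N_0^{b-1},\qquad\Gamma_{i+1}:=(1-4\epsilon_i)\Gamma_i .
\]
For large $N_0$ we have $\Gamma_i\geq\Gamma_0/2$, and therefore $\Gamma_iN_j\geq cN_j^b$ for all $i,j$. Call $\omega$ \emph{$i$-bad} if $g_{N_i}(\omega)<\Gamma_iN_i$.

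\begin{lem}\label{lem:sparse}
There is an event $\cG$, with $\bQ(\cG)\to1$ as $N_0\to\infty$, on which the following holds. For every $i\geq0$ and every $\omega\in\bT^D$, at most $\epsilon_iN_i$ of the points $\tau^{jN_i}\omega$, $0\leq j<N_i$, are $i$-bad.
\end{lem}
\begin{proof}
For $i\geq1$, let $R^{(i)}$ be the defect of the splitting of $N_i$ into $N_{i-1}$ blocks of length $N_{i-1}$. We say that a point \emph{fails at stage} $0$ if $g_{N_0}<2\Gamma_0N_0$ there. It \emph{fails at stage} $i\geq1$ if $R^{(i)}>\epsilon_{i-1}\Gamma_{i-1}N_i$ there.

Fix $i$ and $\omega$, and use the level $k$ with $2^k=N_{i+1}$. If $i=0$, leave free the variables of the private cells of all the points $\tau^n\omega$, $0\leq n<N_1$. If $i\geq1$, do so only for those $n<N_{i+1}$ that are multiples of $N_{i-1}$ but not of $N_i$. Condition on all the other variables. The $N_i$ events ``$\tau^{jN_i}\omega$ fails at stage $i$'' then depend on disjoint sets of free variables, so they are independent.

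Each of these events has conditional probability at most $\exp(-cN_i^{3b/4})$. For $i=0$ this follows from Lemma \ref{lem:averaged}(i) if $c_0$ is small, since $s_{k_0}^2N_0=N_0^b$. For $i\geq1$, Lemma \ref{lem:averaged}(ii) gives the bound
\[
\exp\bigl(CN_{i-1}k^2-\epsilon_{i-1}\Gamma_{i-1}N_i\bigr),
\]
and $Ck^2\leq\frac12\epsilon_{i-1}\Gamma_{i-1}N_{i-1}$ when $N_0$ is large. Therefore more than $\epsilon_iN_i$ of the events occur with probability at most $2^{N_i}\exp(-cN_i^{1+b/2})$.

Take a net in $\bT^D$ of mesh $e^{-CN_i}$ and cardinality at most $e^{C'N_i}$. Let $\cG$ be the event that, for every $i$ and every point $\omega$ of the $i$th net, at most $\epsilon_iN_i$ of the above failures occur. Then $\bQ(\cG)\to1$.

It remains to pass from the nets to all points. Suppose that $\dist(\omega,\omega')\leq e^{-CN_i}$, with $C$ large, and that $n\leq N_i$. Then $T^n_{\omega'}\circ(T^n_\omega)^{-1}$ and its inverse are bounded in $C^d$. By Lemma \ref{lem:basic}(ii), $|g_n(\omega)-g_n(\omega')|\leq C$. Since $\tau$ is an isometry, the same holds at $\tau^j\omega$ and $\tau^j\omega'$ for every $j$. Hence, on $\cG$ and for every $\omega$, all but $\epsilon_iN_i$ of the points $\tau^{jN_i}\omega$ satisfy
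\[
g_{N_0}\geq\Gamma_0N_0\quad\text{if }i=0,\qquad R^{(i)}\leq2\epsilon_{i-1}\Gamma_{i-1}N_i\quad\text{if }i\geq1 .
\]
This is the claim for $i=0$. If the claim holds for $i-1$, then at each point where the second inequality holds,
\[
g_{N_i}\geq(1-\epsilon_{i-1})\Gamma_{i-1}N_i-CN_{i-1}-2\epsilon_{i-1}\Gamma_{i-1}N_i\geq\Gamma_iN_i .
\]
This completes the induction.
\end{proof}

Let $N_{i+1}\leq n<N_{i+2}$. Split $n$ into $K\leq2n/N_i$ blocks, all of length $N_i$ except possibly the last. Complete windows of length $N_{i+1}$ cover at least half of $[0,n)$. So, on $\cG$, Lemma \ref{lem:sparse} shows that the values of $g$ on the $K$ blocks add up to at least $\Gamma_0n/8$. Apply Lemma \ref{lem:averaged}(ii) with $2^k=N_{i+2}$. For every $\omega$ we find
\[
\bE\bigl[\mathbf 1_\cG\,\Psi_n(\omega)\bigr]\leq e^{-\Gamma_0n/8}\,\bE\,e^{R(\omega)}\leq e^{-\Gamma_0n/8+CKk^2}\leq e^{-\Gamma_0n/16}.
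\]
Integrate in $\omega$ and sum over $n$. For almost every perturbation in $\cG$,
\[
\int\sum_ne^{\Gamma_0n/20}\,\Psi_n(\omega)\,\bP(d\omega)<\infty .
\]
This gives \eqref{eq:goal1} and \eqref{eq:goal2}, as well as the integrability of $C_{\omega,\beta}$.

\begin{proof}[Proof of Corollary \ref{cor:flow}]
Use the above construction with $D=1$, $r=0$ and $\bar T_\omega=\mathrm{id}$. For $\sigma\in[0,1]$ put $V((\sigma,y),\cdot):=Z(\sigma,y-\sigma\alpha,\cdot)$. As $Z$ is flat at $\sigma=0$ and $\sigma=1$, this is a smooth field on $\bT^2\times M$. If the initial phase is $(0,\omega)$, the flow map at time $n$ is $T^n_\omega$. The claim then follows from (a) with $\beta=1$. Other times and other phases differ from these by a stretch of flow of bounded duration, which is a bounded operator on $H^{\pm1}$.
\end{proof}

\section{Quenched CLT}\label{sec:quenched}
We treat the two theorems together. We only consider perturbations for which \eqref{eq:goal2} holds, and we will discard a further null set of them. Write $\|\cdot\|$ for the norm of $L^2(\Leb)$, and set
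\[
c_n(\omega):=\Leb(f\cdot f\circ T^n_\omega),\qquad Y_\beta(\omega):=\sum_{n\geq0}\Phi(T^n_\omega)^{\frac\beta{d+2\beta}} .
\]
By \eqref{eq:goal2} and Lemma \ref{lem:basic}, $Y_\beta\in L^1(\bP)$ and $\sum_nn\int|c_n|\,d\bP<\infty$. In particular the series \eqref{eq:variance} converges, and $\Sigma^2$ is a continuous function of $f\in H^\beta$. For each finite set $I\subset\bN$,
\begin{equation}\label{eq:sums}
\Bigl\|\sum_{j\in I}f\circ T^j_\omega\Bigr\|^2\leq C_\beta\|f\|_{H^\beta}^2\sum_{j\in I}Y_\beta(\tau^j\omega).
\end{equation}

By Birkhoff's theorem, for almost every $\omega$ and every rational $\beta>0$, the upper limit of $\|S_N\|^2/N$ is thus bounded by a constant times $\|f\|_{H^\beta}^2$, uniformly in $f$. So it suffices to prove the CLT for a countable set of smooth functions $f$ that is dense among the zero mean functions of each $H^\beta$. The same bound shows that the characteristic functions of $N^{-1/2}S_N$ are equicontinuous. Hence it is enough to prove, for one smooth $f$ and one $z\in\bR$, that almost surely
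\begin{equation}\label{eq:char}
\Leb\bigl(e^{izS_N/\sqrt N}\bigr)\to e^{-z^2\Sigma^2/2}.
\end{equation}

Divide $[0,N)$ into blocks $I_1,\dots,I_J$ of length $\lfloor N^{2/5}\rfloor$, separated by gaps of length $\ell:=\lfloor N^{1/3}\rfloor$, leaving a final piece of length at most $2N^{2/5}$. Put
\[
W_j:=\sum_{n\in I_j}f\circ T^n_\omega,\qquad G_j:=e^{izW_j/\sqrt N}.
\]

The times outside the blocks have density tending to zero. Truncating $Y_\beta$ and applying Birkhoff's theorem, we see that their contribution to the right side of \eqref{eq:sums} is $o(N)$ almost surely. Therefore
\begin{equation}\label{eq:blocks}
\Leb\bigl(e^{izS_N/\sqrt N}\bigr)=\Leb(G_1\cdots G_J)+o(1).
\end{equation}

Next, expand $\|W_j\|^2$ into correlations $c_n(\tau^i\omega)$. For each fixed lag $n$, the indices $i<N$ that are missing from $\sum_j\|W_j\|^2$ have density tending to zero. The lags larger than $m$ are controlled by the Birkhoff average of $\sum_{n>m}|c_n|$, whose integral is small for large $m$. Hence $\frac1N\sum_j\|W_j\|^2\to\Sigma^2$ almost surely. Since $\Leb(W_j)=0$ and $|W_j|\leq N^{2/5}\|f\|_\infty$, Taylor's formula gives
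\begin{equation}\label{eq:product}
\prod_{j=1}^J\Leb(G_j)=\prod_{j=1}^J\Bigl(1-\frac{z^2\|W_j\|^2}{2N}\bigl(1+\cO(N^{-1/10})\bigr)\Bigr)\to e^{-z^2\Sigma^2/2}.
\end{equation}

It remains to compare the right side of \eqref{eq:blocks} with the left side of \eqref{eq:product}. By telescoping, they differ by at most $\sum_{j<J}|\Theta_j|+o(1)$, where
\[
\Theta_j:=\Leb(G_1\cdots G_j\,G_{j+1})-\Leb(G_1\cdots G_j)\,\Leb(G_{j+1}).
\]
Let the $j$th gap be $[n,n+\ell)$, and let $\omega_j:=\tau^n\omega$. We can write $G_1\cdots G_j=F\circ T^n_\omega$ and $G_{j+1}=F'\circ T^{n+\ell}_\omega$, with $|F|=|F'|=1$. Here $F$ depends only on the maps used before the gap, and $F'$ only on those used after it. Thus
\[
\Theta_j=\Leb\bigl((F-\Leb(F))\cdot(F'-\Leb(F'))\circ T^\ell_{\omega_j}\bigr).
\]
The functions $F$ and $F'$ may be very irregular, and this is why we need \eqref{eq:sandwich}.

Take $k$ with $2^{k-1}<N\leq2^k$. By \eqref{eq:fresh} and the Borel--Cantelli lemma, for almost every $\omega$ and all large $N$ the points $\tau^i\omega$, $0\leq i<N$, are $k$-fresh. Condition on all the variables except those of the private cells of the first and the last point of the gap. Then $F$ and $F'$ are fixed, and
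\[
T^\ell_{\omega_j}=h_+\circ\xi_2\circ V\circ\xi_1\circ h_- .
\]
The maps $h_\pm$ and $V$ are fixed as well, and $\xi_1,\xi_2$ are independent copies of $\xi_{s_k,t}$. By Lemma \ref{lem:basic}(ii), $\Phi(V)\leq C\Psi_\ell(\omega_j)$ for all values of the two variables. So \eqref{eq:sandwich} and Chebyshev's inequality give
\[
\bQ\bigl(|\Theta_j|>N^{-2},\ g_\ell(\omega_j)\geq\ell^{b/2}\bigr)\leq CN^4\,2^{2qk^2}e^{-\ell^{b/2}}.
\]
This is summable over $j$ and $N$.

On the other hand, fix the perturbation. By \eqref{eq:goal2}, the $\bP$-probability that $g_\ell(\omega_j)<\ell^{b/2}$ for some $j<J$ is $\cO(N^{3/5-7/3})$, which is summable too. By the Borel--Cantelli lemma and Fubini's theorem, for almost every perturbation under consideration and almost every $\omega$, we have $\sum_j|\Theta_j|\leq1/N$ for all large $N$. Together with \eqref{eq:blocks} and \eqref{eq:product}, this proves \eqref{eq:char}, and hence (c).

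Finally, the convergence of $\sum_nn\int|c_n|\,d\bP$ gives
\[
\int\|S_N(\omega)\|^2\,\bP(d\omega)=N\Sigma^2+\cO(1).
\]
If $f$ is an $L^2$ coboundary for the skew product $(\omega,x)\mapsto(\tau\omega,T_\omega x)$, the left side is bounded, and so $\Sigma^2=0$. Conversely, if $\Sigma^2=0$, then the sums $S_N$ are bounded in $L^2(\bP\times\Leb)$. Any weak limit point $\psi$ of their Ces\`aro averages satisfies $f(x)=\psi(\omega,x)-\psi(\tau\omega,T_\omega x)$. This completes the proofs of Theorems \ref{thm:general} and \ref{thm:torus}.

\end{document}
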